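# A formula for the associated cycle of a Harish-Chandra module, and the Lusztig–Vogan bijection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adams and Vogan gave an algorithm for the associated variety of a Harish-Chandra module and the multiplicities of its components. For every real reductive algebraic group, we give an explicit finite formula for the full associated cycle, isotropy representations included. It rests on a canonical basis of the equivariant K-theory of the nilpotent cone. For connected groups with one conjugacy class of Cartan subgroups, the method also proves the Lusztig–Vogan bijection and gives a closed formula for it. These groups include all complex groups and all $GL(n,\mathbb H)$.

## 1. Introduction

Let $G(\mathbb R)$ be a real form of a connected complex reductive group $G$, with Cartan involution $\theta$. Put $K=G^\theta$, which may be disconnected, and write $\mathfrak g=\mathfrak k\oplus\mathfrak s$. Identify $\mathfrak s$ with $\mathfrak s^*$ by the trace form of a faithful $\theta$-stable representation. Let $\mathcal N\subset\mathfrak s$ be the nilpotent cone.

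An *orbit* means a $K$-orbit in $\mathcal N$. A *geometric parameter* is a pair $(Y,\tau)$, where $Y=K\cdot e$ is an orbit and $\tau$ is an irreducible representation of $K^e$. Write $\mathbf K(Z)$ for the Grothendieck group of $K$-equivariant coherent sheaves on $Z$.

A finite length $(\mathfrak g,K)$-module $X$ has a class $[\operatorname{gr}X]\in\mathbf K(\mathcal N)$ and an associated variety $\operatorname{AV}(X)=\operatorname{supp}\operatorname{gr}X$. On each orbit $K\cdot e$ open in $\operatorname{AV}(X)$, the sheaf $\operatorname{gr}X$ determines the class of a nonzero representation of $K^e$, the *isotropy representation*. These data form the *associated cycle* [V2].

### Previous results

The best general result I know is that of Adams and Vogan [AV, §13], which builds on Achar's work. From the Kazhdan–Lusztig character formula of $X$, it computes $\operatorname{AV}(X)$ and the dimensions of the isotropy representations. It has three limitations.

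1. It does not give the isotropy representations. These are known for special families; see for example [DM].
2. It solves a linear system of infinite rank. For complex groups the truncation uses a bound whose constant is unspecified and whose proof is omitted [AV, Prop. 8.9(2)]. For real groups the truncation is omitted.
3. Its basis of $\mathbf K(\mathcal N)$ depends on choices and is not indexed by geometric parameters.

For complex groups, Bezrukavnikov [B1, B2] constructed a canonical basis indexed by geometric parameters and identified it with Ostrik's basis [O]. He thereby proved the Lusztig–Vogan bijection between geometric parameters and dominant weights. The bijection is explicit in type A [A1, R]; its explicit computation in general is listed as open in [A2]. For real groups it fails for $SL(2,\mathbb R)$ [AV, §10]. Cook [Co] recently proved it for $GL(2,\mathbb H)$ and $GL(3,\mathbb H)$.

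### What is new

- **Theorem A** gives the full associated cycle for every $G(\mathbb R)$, from the same input as [AV]. The formula is a finite composition of restrictions, tensor products, polynomial divisions and Borel–Weil–Bott inductions. There is no linear system and no cutoff.
- **Theorem B** gives, for every $G(\mathbb R)$, a canonical basis indexed by geometric parameters.
- **Theorem C** proves the missing bound for every $G(\mathbb R)$, with an explicit constant.
- **Theorem D** proves the Lusztig–Vogan bijection when $K$ is connected and there is one conjugacy class of Cartan subgroups. This covers $GL(n,\mathbb H)$, $Spin(2n+1,1)$ and $E_{6(-26)}$. It also gives a closed formula for the bijection. For complex groups, the formula and the proof are what is new.

Several ideas are borrowed. Graded numerators were used in this setting by Mason-Brown [MB]. The degree conditions in Theorem B are modelled on grade-restriction windows [HL]. The proof of Theorem C adapts the polytope reduction of Špenko and Van den Bergh [SV]. Lemma 5 is a case of non-abelian localization [TW]. Extracting leading coefficients from orthogonality relations goes back to Lusztig; see [CGLP] for affine type A.

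## 2. Statements

Let $\mathsf R(\cdot)$ denote the representation ring. Put $\mathcal A=\mathbb Z[v^{\pm1}]$ and $\mathsf R_v=\mathsf R\otimes\mathcal A$. Write
$$\Lambda(E)=\sum_i(-1)^i\wedge^iE,\qquad \operatorname{Ind}_P^KE=\sum_i(-1)^iH^i(K/P,\,K\times_PE),$$
where $P$ is parabolic and $v$ is treated as a one-dimensional representation.

For each orbit $Y$ choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in Y$, $h\in\mathfrak k$ and $f\in\mathfrak s$. Let $\mathfrak k_j,\mathfrak s_j$ be the eigenspaces of $h$. Put $L_Y=K^h$, and let $P_Y$ be the parabolic subgroup with Levi factor $L_Y$ and Lie algebra $\mathfrak k_{\ge0}$. The group $M_Y=K^{e,h,f}\subset L_Y$ is a Levi factor of $K^e$, so $\mathsf R(K^e)=\mathsf R(M_Y)$.

An *extension* of $(Y,\tau)$ is a class in $\mathbf K(\overline Y)$ restricting to $\tau$ on $Y$. We use three facts from [AV].

- **(F1)** The map $K\times_{P_Y}\mathfrak s_{\ge2}\to\overline Y$ is proper and is an isomorphism over $Y$. Restriction $\mathsf R(L_Y)\to\mathsf R(M_Y)$ is surjective. (Cor. 12.2 and 12.3.)
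- **(F2)** Choose one extension of each geometric parameter. For any closed union of orbits $Z$, those with $Y\subset Z$ form a $\mathbb Z$-basis of $\mathbf K(Z)$. (Cor. 10.1.)
- **(F3)** A class in $\mathbf K(\mathcal N)$ is determined by its $K$-multiplicities. (Cor. 10.9.)

### The operators

For $Q\in\mathsf R_v(L_Y)$ put $Q^{\pm h}(l,v)=Q(lv^{\pm h},v)$. This makes sense because $v^h$ is central in $L_Y$. For $F\in\mathsf R_v(K)$ define $\operatorname{ev}_YF\in\mathsf R_v(M_Y)$ by
$$(\operatorname{ev}_YF)(m,v)=F(mv^h,v).$$
Set
$$D_Y^+=\prod_{j\ge0}\Lambda(v^{j+2}\mathfrak s_j),\qquad D_Y^-=\prod_{j\ge2}\Lambda(v^j\mathfrak k_j),\qquad D_Y=\prod_{j\ge0}\Lambda(v^{j+2}\mathfrak s_j^e).$$
The first two lie in $\mathsf R_v(L_Y)$ and the third in $\mathsf R_v(M_Y)$. Since $\operatorname{ad}e:\mathfrak s_j\to\mathfrak k_{j+2}$ is onto for $j\ge0$, we have $D_Y^+=D_YD_Y^-$ on $M_Y$. Put
$$\eta_Y=\deg_vD_Y=\deg_vD_Y^+-\deg_vD_Y^-.$$

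Each of these polynomials $D$ has constant term $1$ and invertible leading coefficient. So for $b\in\mathbb R$, every Laurent polynomial is uniquely $QD+E$ with all exponents of $E$ in $[b,b+\deg D)$. Call $Q$ the *$b$-quotient* and $E$ the *$b$-remainder*. Define
$$T_Y^bF=\text{the $b$-quotient of }(F|_{L_Y})^h\,D_Y^-\text{ by }D_Y^+,$$
$$I_YQ=\operatorname{Ind}_{P_Y}^K\big(Q^{-h}\,\Lambda(v^2\mathfrak s_{\ge-1})\big).$$
These are additive maps $T_Y^b:\mathsf R_v(K)\to\mathsf R_v(L_Y)$ and $I_Y:\mathsf R_v(L_Y)\to\mathsf R_v(K)$. They depend only on $h$.

List the orbits as $Y_1,\dots,Y_n$ by nonincreasing dimension, and abbreviate the subscript $Y_i$ to $i$. Put $b_{ij}=(\eta_i-\eta_j)/2$. For $\sigma\in\mathsf R(L_i)$ define
$$C_i\sigma=(1-I_nT_n^{b_{in}})\cdots(1-I_{i+1}T_{i+1}^{b_{i,i+1}})\,I_i\sigma. \tag{1}$$
Extend $C_i$ to $\mathsf R_v(L_i)$ by $\mathcal A$-linearity. We extend all operators to rational coefficients.

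### The input

Let $S$ be a standard module attached to a $\theta$-stable maximal torus $H$. Let $G_1$ be the centralizer of the identity component of $H^\theta$; its roots are the real roots. Put $K_1=G_1\cap K$ and $W_1=W(G_1,H)$.

The class of $S$ is cohomologically induced from a principal series of $G_1$, through a $\theta$-stable parabolic $G_1U$ ([ALTV, §9], [AV, §11]). Let $U^-$ be opposite to $U$ and put $P_S=K_1(U^-\cap K)$. The generalized Blattner formula [V1, Thm. 6.3.12] reads
$$S|_K=\operatorname{Ind}_{P_S}^K\big(\operatorname{Sym}(\mathfrak u\cap\mathfrak s)\otimes\operatorname{ind}_{H^\theta}^{K_1}\delta\big). \tag{2}$$
Here $\delta$ is the restriction to $H^\theta$ of the inducing character, multiplied by $\det(\mathfrak u\cap\mathfrak s)$.

Extend $\delta$ to an algebraic character $\tilde\delta$ of $H$. The average $|W_1|^{-1}\sum_{w\in W_1}w\tilde\delta$ defines an element of $\mathsf R(G_1)\otimes\mathbb Q$. Let $\omega$ be its restriction to $K_1$. Let $d_1,d_2,\dots$ be the degrees of the basic invariants of $W_1$ on $\mathfrak h\cap\mathfrak s$. Put
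$$F_S=\prod_k(1-v^{2d_k})\cdot\operatorname{Ind}_{P_S}^K\big(\omega\,\Lambda(v^2(\mathfrak u^-\cap\mathfrak s))\big).$$
If $[X]=\sum m_S[S]$ is the character formula of $X$, put $F_X=\sum m_SF_S$.

### The results

**Theorem A.** Let $X$ be any finite length $(\mathfrak g,K)$-module. Define
$$\boxed{\ \sigma_i(X)=\Big(T_i^0\,(1-C_{i-1}T_{i-1}^0)\cdots(1-C_1T_1^0)\,F_X\Big)\Big|_{v=1}\ }$$
in $\mathsf R(L_i)\otimes\mathbb Q$, and put $\tau_i(X)=\sigma_i(X)|_{M_i}$.

1. $\operatorname{AV}(X)$ is the union of the $\overline{Y_i}$ with $\dim\sigma_i(X)\ne0$.
2. If $Y_i$ is open in $\operatorname{AV}(X)$, its isotropy representation is $\tau_i(X)$.
3. Every $\tau_i(X)$ is integral and independent of all choices. The family $(\tau_i(X))_i$ and the $K$-module $X|_K$ determine each other.

Let $(k,z)\in K\times\mathbb C^\times$ act on $\mathfrak s$ by $z^{-2}\operatorname{Ad}k$, and let $v$ be the character $z$. The equivariant K-group of $\mathfrak s$ is $\mathsf R_v(K)$. We call the class of a sheaf there its *numerator*; it equals the graded character of the sections times $\Lambda(v^2\mathfrak s)$.

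Let $\mathcal K\subset\mathsf R_v(K)$ be the ideal spanned by numerators of sheaves supported on $\mathcal N$. By Lemma 1 below, $\mathcal K$ is the $K\times\mathbb C^\times$-equivariant K-group of $\mathcal N$. So forgetting the grading defines a map $\mathcal K\to\mathbf K(\mathcal N)$.

**Theorem B.** For each geometric parameter $(Y,\tau)$ there is a unique $C(Y,\tau)\in\mathcal K$ such that

- (a) $\operatorname{ev}_YC(Y,\tau)=\tau D_Y$;
- (b) for every orbit $Y'\ne Y$, the exponents of $\operatorname{ev}_{Y'}C(Y,\tau)$ lie in $\big[\tfrac{\eta_Y-\eta_{Y'}}2,\tfrac{\eta_Y+\eta_{Y'}}2\big)$.

These elements form an $\mathcal A$-basis of $\mathcal K$. Their images $c(Y,\tau)\in\mathbf K(\mathcal N)$ are extensions of the $(Y,\tau)$ and form a $\mathbb Z$-basis. Extending linearly in $\tau$, we have $C_i\sigma=C(Y_i,\sigma|_{M_i})$ and
$$[\operatorname{gr}X]=\sum_ic(Y_i,\tau_i(X)). \tag{3}$$

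To obtain a prescribed $C(Y,\tau)$ from (1), one needs some $\sigma$ restricting to $\tau$. The next theorem reduces this problem, left open in [AV, Cor. 12.3], to one explicit finite linear system. Write $\|\tau\|$ for the length of a highest weight of $\tau$.

**Theorem C.** Every irreducible representation $\tau$ of $M_Y$ is the restriction of an integer combination of irreducible representations $\pi$ of $L_Y$ satisfying
$$\|\pi\|\le\|\tau\|+\|\rho_{L_Y}\|+\sum_\beta\|\beta\|.$$
Here $\beta$ runs over the weights of $\mathfrak s_2$, with multiplicity.

For the last theorem assume:

> **(∗)** $K$ is connected, and $G(\mathbb R)$ has one conjugacy class of Cartan subgroups.

Let $T\subset K$ be a maximal torus, with Weyl group $W$, a set of positive roots, and irreducible characters $\chi_\mu$. Put $a=\dim\mathfrak s^T$. By (∗), the Cartan subalgebra $\mathfrak g^T$ has no real roots and no noncompact imaginary roots. Each pair of complex roots $\{\alpha,\theta\alpha\}$ contributes one line to $\mathfrak k$ and one to $\mathfrak s$, of the same $T$-weight. So the nonzero weights of $\mathfrak s$ form a $W$-stable set $\Sigma$ of roots of $K$, each of multiplicity one.

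Put $t_\alpha=v^2$ for $\alpha\in\Sigma$, and $t_\alpha=0$ for the other roots. For any weight $\mu$ define
$$E_\mu=(1-v^2)^a\sum_{w\in W}w\Big(e^\mu\prod_{\alpha>0}\frac{1-t_\alpha e^{-\alpha}}{1-e^{-\alpha}}\Big).$$
For dominant $\mu$ this is a multiple of a Hall–Littlewood polynomial. It is $F_S$ for the tempered module $S$ with real infinitesimal character and lowest $K$-type $\chi_\mu$; here $G_1=H$ and $\delta=\mu$. Write $[\mu]=[\operatorname{gr}S]$.

Let $W'_\mu$ be generated by the reflections in those simple roots that lie in $\Sigma$ and are orthogonal to $\mu$. Let $n_\mu$ be the length of its longest element.

**Theorem D.** Assume (∗), and let $\mu$ be dominant.

1. For every orbit $Y$,
$$\deg_v\operatorname{ev}_YE_\mu\le a+n_\mu+\eta_Y/2.$$
Equality holds for exactly one orbit $Y_\mu$. The leading coefficient there is $\pm\tau_\mu$, with $\tau_\mu$ irreducible.
2. The map $\mu\mapsto(Y_\mu,\tau_\mu)$ is a bijection from dominant weights to geometric parameters.
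3. We have $c(Y_\mu,\tau_\mu)\in\pm[\mu]+\sum_{\nu<\mu}\mathbb Z[\nu]$. Every extension of $(Y_\mu,\tau_\mu)$ involves some $[\nu]$ with $\nu\ge\mu$.

Part 3 says that $[\mu]$ is the smallest possible top term of an extension. This is the defining property of the Lusztig–Vogan bijection.

## 3. Restriction to orbits

The Koszul resolution of $K\times_PV$ in $K/P\times\mathfrak s$ gives the following standard fact. Let $V\subset\mathfrak s$ be a subspace stable under a parabolic $P$. The derived pushforward of the virtual bundle $\sigma\in\mathsf R_v(P)$ along $K\times_PV\to\mathfrak s$ has numerator
$$\operatorname{Ind}_P^K\big(\sigma\,\Lambda(v^2V^\perp)\big). \tag{4}$$

For a closed union of orbits $Z$, let $\mathcal K(Z)$ be its $K\times\mathbb C^\times$-equivariant K-group. The stabilizer of $e$ in $K\times\mathbb C^\times$ has Levi factor $\{(mz^h,z)\}\cong M_Y\times\mathbb C^\times$. So if $Y$ is open in $Z$, a class $x\in\mathcal K(Z)$ has a restriction $x|_Y\in\mathsf R_v(M_Y)$.

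**Lemma 1.**

1. Let $x\in\mathcal K(Z)$ have numerator $F$. Then $\operatorname{ev}_YF=0$ if $Y\not\subset Z$, and $\operatorname{ev}_YF=x|_Y\cdot D_Y$ if $Y$ is open in $Z$.
2. Let $x\in\mathcal K(\mathcal N)$ have numerator $F$. If $\operatorname{ev}_YF=0$ for all $Y\not\subset Z$, then $x$ comes from $\mathcal K(Z)$. In particular $\mathcal K(\mathcal N)\cong\mathcal K$.
3. Let $F\in\mathcal K$, and let $Y$ be maximal in the closure order among orbits with $\operatorname{ev}_YF\ne0$. Then $D_Y$ divides $\operatorname{ev}_YF$. Hence the extreme exponents of $\operatorname{ev}_YF$ differ by at least $\eta_Y$.

*Proof.* (1) The element $\operatorname{ev}_YF$ is the class of the derived fibre at $e$, so it vanishes off the support. If $Y$ is open in $Z$, then on the complement of $Z\setminus Y$ the class is pushed forward from the smooth subvariety $Y$. The conormal space of $Y$ at $e$ is $\bigoplus_jv^{j+2}\mathfrak s_j^e$. Now apply the self-intersection formula [CG, §5.4].

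(2) Suppose $x$ comes from $x'\in\mathcal K(Z')$ with $Z'\supsetneq Z$. An orbit $Y\subset Z'\setminus Z$ of maximal dimension is open in $Z'$. Since $D_Y$ is not a zero divisor, (1) gives $x'|_Y=0$. By the localization sequence, $x'$ comes from $Z'\setminus Y$. Repeat. The case $Z=\emptyset$ shows that the numerator map is injective.

(3) Apply (2) and (1) to the union of the closures of the orbits where the evaluation is nonzero. The last assertion holds because the extreme coefficients of $D_Y$ are units. ∎

**Lemma 2.**

1. $I_YQ$ comes from $\mathcal K(\overline Y)$, and $\operatorname{ev}_YI_YQ=Q|_{M_Y}D_Y$.
2. $(T_Y^bF)|_{M_Y}$ is the $b$-quotient of $\operatorname{ev}_YF$ by $D_Y$. Hence $\operatorname{ev}_Y(1-I_YT_Y^b)F$ is the $b$-remainder.

*Proof.* (1) Apply (4) with $V=\mathfrak s_{\ge2}$, so that $V^\perp=\mathfrak s_{\ge-1}$. By (F1), the pushforward of $Q^{-h}$ restricts on $Y$ to $Q|_{M_Y}$. Now use Lemma 1(1).

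(2) Write $\operatorname{ev}_YF=QD_Y+E$, with the exponents of $E$ in $[b,b+\eta_Y)$. On $M_Y$ we get
$$(\operatorname{ev}_YF)D_Y^-=QD_Y^++ED_Y^-.$$
The exponents of $ED_Y^-$ lie in $[b,b+\deg D_Y^+)$. Uniqueness of division gives $Q=(T_Y^bF)|_{M_Y}$. ∎

**Lemma 3.** $F_X$ lies in $\mathcal K\otimes\mathbb Q$, and its image in $\mathbf K(\mathcal N)\otimes\mathbb Q$ is $[\operatorname{gr}X]$.

*Proof.* It suffices to treat a standard module $S$. Let $\mathcal N_1\subset\mathfrak g_1\cap\mathfrak s$ be the zero scheme of the basic $K_1$-invariants. By Kostant and Rallis [KR], it is a complete intersection of degrees $d_k$, and $\mathbb C[\mathcal N_1]\cong\operatorname{ind}_{H^\theta}^{K_1}1$. Every element of $W_1$ has a representative in $K_1$, so
$$\omega\otimes\mathbb C[\mathcal N_1]=|W_1|^{-1}\sum_w\operatorname{ind}_{H^\theta}^{K_1}(w\delta)=\operatorname{ind}_{H^\theta}^{K_1}\delta.$$

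Push $\omega$ forward along the proper map
$$K\times_{P_S}\big(\mathcal N_1+(\mathfrak u^-\cap\mathfrak s)\big)\to\mathfrak s,$$
whose image lies in $\mathcal N$. By (4) and the Koszul resolution of $\mathcal N_1$, the result has numerator $F_S$. Its $K$-multiplicities are given by the right side of (2). Now apply (F3). ∎

## 4. Proofs of Theorems A and B

**Uniqueness in Theorem B.** Allow any $\tau\in\mathsf R(M_Y)$. The difference of two solutions has $\operatorname{ev}_Y=0$ and satisfies (b). If it were nonzero, some evaluation would be nonzero by Lemma 1(2). At a maximal such orbit $Y'$, the exponents would lie in a half-open interval of length $\eta_{Y'}$. This contradicts Lemma 1(3).

**Existence.** If $k<j$, then $Y_k\not\subset\overline{Y_j}$, so $\operatorname{ev}_k\circ I_j=0$. In (1), the initial term $I_i\sigma$ therefore has evaluation $0$ at $Y_k$ for $k<i$, and evaluation $\sigma|_{M_i}D_i$ at $Y_i$.

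By Lemma 2, the factor indexed by $j>i$ moves the exponents at $Y_j$ into $[b_{ij},b_{ij}+\eta_j)$. It changes no earlier evaluation. So $C_i\sigma$ satisfies (a) and (b) with $\tau=\sigma|_{M_i}$. By (F1), every $\tau$ arises in this way. By uniqueness, $C_i\sigma$ depends only on $\sigma|_{M_i}$.

**Support.** By (b) and Lemma 1(3), the only possible maximal orbit where $C(Y,\tau)$ has nonzero evaluation is $Y$. So $C(Y,\tau)$ comes from $\overline Y$ and restricts to $\tau$ on $Y$. Thus the $c(Y,\tau)$ are extensions, and they form a basis by (F2). The $C(Y,\tau)$ are $\mathcal A$-independent: evaluate a relation at the first orbit that occurs in it.

**Expansion.** Given $F\in\mathcal K$, define
$$F_1=F,\qquad Q_i=T_i^0F_i,\qquad F_{i+1}=F_i-C_iQ_i.$$
We claim that $\operatorname{ev}_kF_i=0$ for $k<i$. Assume this for $i$. By Lemma 1, $D_i$ divides $\operatorname{ev}_iF_i$. By Lemma 2, the quotient is $Q_i|_{M_i}$. Hence $\operatorname{ev}_iF_{i+1}=0$, and the earlier evaluations remain zero. This proves the claim.

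Consequently $F_{n+1}=0$, and
$$F=\sum_iC(Y_i,Q_i|_{M_i}).$$
So the $C(Y,\tau)$ span $\mathcal K$. Apply this identity, with rational coefficients, to $F_X$, and forget the grading. By Lemma 3 we obtain (3). This proves Theorem B.

**Proof of Theorem A.** By (3), the $\tau_i(X)$ record the coordinates of $[\operatorname{gr}X]$ in a $\mathbb Z$-basis. That basis involves no choices, since all triples for a given orbit are $K$-conjugate. Together with (F3), this gives part 3.

Apply (F2) to $Z=\operatorname{AV}(X)$. It shows that $\tau_i(X)=0$ unless $Y_i\subset Z$, and that (3) holds in $\mathbf K(Z)$. Restricting (3) to an orbit $Y_i$ open in $Z$ gives part 2. For such an orbit $\dim\sigma_i(X)=\dim\tau_i(X)>0$, and part 1 follows. ∎

**Example.** For $SL(2,\mathbb R)$ write $\mathsf R(K)=\mathbb Z[t^{\pm1}]$ and $q=v^2$. Then $C(Y^\pm,1)=1-qt^{\pm2}$ and $C(0,1)=(1-qt^2)(1-qt^{-2})$. The trivial module is a principal series minus two discrete series, so
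$$\begin{aligned}F_X&=(1-q^2)-(t^2-q)-(t^{-2}-q)\\&=(1-q^{-1})\big(C(Y^+,1)+C(Y^-,1)\big)+(2q^{-1}-1)\,C(0,1).\end{aligned}$$
At $q=1$ the coefficients are $0,0,1$, as they should be.

## 5. Proof of Theorem C

Write $L=L_Y$, $M=M_Y$ and $\rho=\rho_L$. Fix a maximal torus $T\subset L^0$, and identify real weights with real coweights using the form. A highest weight of an $L$-module means one of its restriction to $L^0$.

The rational polytope $\Pi=\sum_\beta[-\beta,\beta]$ is stable under $N_L(T)$. For dominant $\nu$ write
$$\nu+\rho=p(\nu)+\xi(\nu),$$
where $p(\nu)$ is the point of $\Pi$ nearest to $\nu+\rho$. The vector $\xi(\nu)$ is rational, and $p(\nu)$ maximizes $\langle\cdot,\xi(\nu)\rangle$ on $\Pi$. Also $\xi(\nu)$ is dominant. Indeed, it is the gradient of the convex Weyl-invariant function $\frac12\operatorname{dist}(\cdot,\Pi)^2$ at a strictly dominant point.

The number $d(\pi)=\|\xi(\nu)\|$ is the same for all highest weights $\nu$ of an irreducible $\pi$. It takes finitely many values below any bound.

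By (F1) there is $\sigma\in\mathsf R(L)$ with $\sigma|_M=\tau$. Choose it to minimize first the maximum $d$ of $d(\pi)$ over its constituents, and then the number of constituents attaining $d$. It suffices to show that $d\le\|\tau\|+\|\rho\|$. Suppose not.

**The top part of $\sigma$.** Choose a highest weight $\mu$ of a constituent of $\sigma$ such that $\xi=\xi(\mu)$ has length $d$. Put $c=\langle\mu,\xi\rangle$. Since $0\in\Pi$,
$$c\ge d^2-d\|\rho\|>d\|\tau\|. \tag{5}$$
For every highest weight $\nu$ of a constituent of $\sigma$,
$$\langle\nu+\rho,\xi\rangle\le\max_\Pi\langle\cdot,\xi\rangle+d^2=\langle\mu+\rho,\xi\rangle,$$
with equality exactly when $\xi(\nu)=\xi$.

Let $\sigma'$ be the part of $\sigma$ formed by the constituents having such a highest weight. Let $\sigma_\xi\in\mathsf R(L^\xi)$ be the $c$-eigenspace of $\xi$ in $\sigma$. Let $P\subset L$ be the parabolic with Levi factor $L^\xi$ on whose Lie algebra $\xi\le0$. Then
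$$\operatorname{Ind}_P^L\sigma_\xi=\sigma'.$$
For connected $L$ this is the Borel–Weil–Bott theorem. In general, sort the $L^0$-summands of a constituent by the value of $\xi(\nu)$. The resulting blocks are permuted transitively by $L$, and the block for $\xi$ has stabilizer $L^0L^\xi$. So the constituent is induced from that block, to which Borel–Weil–Bott applies.

**A class that vanishes on $M$.** Choose $V\in\{\mathfrak s_2,\mathfrak s_{-2}\}$ with $\operatorname{tr}(\xi|V)\ge0$, and grade $V$ by the eigenvalues of $\xi$. Put
$$\kappa=\operatorname{Ind}_P^L\big(\sigma_\xi\,\Lambda((V_{>0})^*)\big).$$
In the $L$-equivariant K-group of $V$, this is the pushforward of $\sigma_\xi$ from $L\times_PV_{\le0}$. We claim that $\kappa|_M=0$.

The polynomial $\Delta(x)=\det\big((\operatorname{ad}x)^2:V^*\to V\big)$ on $V$ is semi-invariant, with character $(\det V)^2$. It is nonzero at $e$, respectively $f$. If $\Delta(x)\ne0$, then $[\mathfrak l,x]=V$. So $V^\circ=\{\Delta\ne0\}$ is the open orbit $L/M$. It suffices to show that $\sigma_\xi$ gives the zero class on $V_{\le0}\cap V^\circ$.

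Suppose $x$ lies in this set, and let $x_0$ be its component in $V_0$. As $s\to+\infty$,
$$\exp\big(2s\operatorname{tr}(\xi|V)\big)\,\Delta(x)=\Delta(\exp(s\xi)x)\longrightarrow\Delta(x_0).$$
Thus the trace is zero and $x_0\in V^\circ$. So our class is pulled back from $V_0\cap V^\circ$.

Every point $y$ of $V_0\cap V^\circ$ satisfies $[\mathfrak l^\xi,y]=V_0$, so this set is a single $L^\xi$-orbit. The stabilizer of $y$ in $L^\xi$ is $(M')^\xi$, where $M'=L^y$ is a conjugate of $M$ whose Lie algebra contains $\xi$. The restriction of $\sigma_\xi$ to $(M')^\xi$ is the $c$-eigenspace of $\xi$ in the corresponding conjugate of $\tau$. It is zero by (5). This proves the claim.

**The contradiction.** The class $\kappa-\sigma'$ is the alternating sum of the cohomology groups coming from $\wedge^k(V_{>0})^*$ with $k\ge1$. Filter the exterior powers by weights and apply Bott's theorem. For each highest weight $\nu'$ in these groups, $\nu'+\rho$ is $N_L(T)$-conjugate to some
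$$\nu+\rho-\gamma=(p(\nu)-\gamma)+\xi.$$
Here $\xi(\nu)=\xi$, and $\gamma$ is the sum of a nonempty subset of the weights of $V_{>0}$.

Write $p(\nu)=\sum c_\beta\beta$ over the weights of $V$, with $|c_\beta|\le1$. Since $p(\nu)$ maximizes $\xi$, we have $c_\beta=1$ for the weights of $V_{>0}$. Hence $p(\nu)-\gamma$ lies in $\Pi$ and does not maximize $\xi$. It is therefore not the point of $\Pi$ nearest to $(p(\nu)-\gamma)+\xi$. This gives $\|\xi(\nu')\|<d$.

So $\sigma-\kappa$ restricts to $\tau$ and contradicts the choice of $\sigma$. ∎

## 6. Proof of Theorem D

Assume (∗). Let $F\mapsto\overline F$ be the substitution $v\mapsto v^{-1}$, and put $\iota F=(-1)^a\overline F$. Let $F\mapsto F^*$ dualize the coefficients and fix $v$. Write $[\,\cdot\,]^K$ for the multiplicity of the trivial representation. For $F,F'\in\mathcal K$ put
$$(F,F')=\big[FF'^*/\Lambda(v^2\mathfrak s)\big]^K,$$
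expanded in increasing powers of $v$. This form is $\mathcal A$-bilinear. It is symmetric because $\mathfrak s$ is self-dual. For dominant $\mu$ set
$$\hat E_\mu=v^{-a-n_\mu}E_\mu.$$

The first lemma follows the standard theory of Hall–Littlewood polynomials and [O, §2].

**Lemma 4.**

1. The $\hat E_\mu$ form an orthogonal $\mathcal A$-basis of $\mathcal K$, and $(-1)^a(\hat E_\mu,\hat E_\mu)\in1+v^{-1}\mathbb Z[v^{-1}]$.
2. $\mathcal K$ has a basis of elements $J_\mu=\iota J_\mu\in\hat E_\mu+\sum_{\nu<\mu}v^{-1}\mathbb Z[v^{-1}]\hat E_\nu$.

*Proof.* Let $B^-$ be the negative Borel subgroup of $K$. Let $\mathfrak s^-\subset\mathcal N$ be the sum of the negative weight spaces of $\mathfrak s$. For every weight $\mu$,
$$E_\mu=\operatorname{Ind}_{B^-}^K\big(e^\mu\,\Lambda(v^2(\mathfrak s^T\oplus\mathfrak s^-))\big).$$
So $E_\mu\in\mathcal K$ by (4).

*Spanning.* By §4, the images of the $I_Y$ span $\mathcal K$. Take $h\in\mathfrak t$ antidominant. Then $P_Y\supset B^-$ and $\mathfrak s_{\ge-1}\supset\mathfrak s^T\oplus\mathfrak s^-$. So $I_YQ$ is an $\mathcal A$-combination of the $E_\mu$, with $\mu$ arbitrary.

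For a simple root $\alpha$ with reflection $s$, the expression
$$(e^{\mu+\alpha/2}+e^{s\mu-\alpha/2})(1-t_\alpha e^\alpha)(1-t_\alpha e^{-\alpha})$$
is $s$-invariant. Weyl antisymmetrization therefore gives
$$E_\mu+E_{s\mu-\alpha}=t_\alpha(E_{\mu+\alpha}+E_{s\mu}).$$
If $\langle\mu,\alpha^\vee\rangle=-1$, this says $E_\mu=t_\alpha E_{s\mu}$. So whenever $\langle\mu,\alpha^\vee\rangle<0$, it expresses $E_\mu$ through strictly higher weights in the convex hull of $W\mu$. By induction, dominant weights suffice to span.

*Triangularity.* Let $\mu$ be dominant. Expand each summand of $E_\mu$ in powers of the $e^{-\alpha}$ with $\alpha>0$. The summand for $w$ has top term $e^{w\mu}\prod_{\alpha>0,\,w\alpha<0}t_\alpha$. This product equals the product of the $t_\alpha$ along a reduced word for $w$. Hence
$$E_\mu\in p_\mu\chi_\mu+\sum_{\nu<\mu}\mathcal A\chi_\nu,\qquad p_\mu=(1-v^2)^a\sum_{w\in W'_\mu}v^{2\ell(w)}. \tag{6}$$
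In particular the $\hat E_\mu$ are independent.

*Orthogonality.* We have
$$E_\mu/\Lambda(v^2\mathfrak s)=\operatorname{Ind}_{B^-}^K\Big(e^\mu\prod_{\alpha>0}(1-t_\alpha e^\alpha)^{-1}\Big).$$
This is $\chi_\mu$ plus a combination of $\chi_\nu$ with $\nu>\mu$. By (6), $(E_\mu,E_\nu)=0$ unless $\nu\ge\mu$, and $(E_\mu,E_\mu)=p_\mu$. Symmetry of the form gives orthogonality. The top term of $p_\mu$ is $(-1)^av^{2a+2n_\mu}$, and part 1 follows.

*The involution.* Applying the longest element $w_0$ inside the Weyl sum gives
$$\iota E_\mu=\pm v^{-2a-|\Sigma|}E_{\mu'},\qquad\mu'=w_0\mu-\sum_{\alpha>0,\ \alpha\notin\Sigma}\alpha. \tag{7}$$
So $\iota$ preserves $\mathcal K$. Poincaré polynomials are palindromic, so $v^{-a-n_\mu}p_\mu$ is $\iota$-fixed. By (6), $\iota\hat E_\mu\in\hat E_\mu+\sum_{\nu<\mu}\mathcal A\hat E_\nu$. Part 2 is now the Kazhdan–Lusztig lemma for a unitriangular antilinear involution [L, Lemma 24.2.1]. ∎

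**Lemma 5.** Put $U_Y=\prod_{j>0}\Lambda\big(v^{-j}(\mathfrak k_j^e)^*\big)$. For $F\in\mathcal K$, the series $[F/\Lambda(v^2\mathfrak s)]^K$ is a Laurent polynomial, and
$$\big[F/\Lambda(v^2\mathfrak s)\big]^K=\sum_Y\big[(\operatorname{ev}_YF)\,U_Y/D_Y\big]^{M_Y},$$
where the right side is expanded in *decreasing* powers of $v$.

*Proof.* Let $F$ be the numerator of a sheaf $\mathcal F$ supported on $\mathcal N$. The left side is the graded dimension of $\Gamma(\mathcal F)^K$. This space is finitely generated over $\mathbb C[\mathfrak s]^K$ and is killed by a power of the augmentation ideal. So it is finite-dimensional.

We have $\Gamma(\mathcal F)=R\Gamma_{\mathcal N}(\mathfrak s,\mathcal F)$. This complex has a finite filtration whose pieces are the local cohomologies along the orbits. Resolve $\mathcal F$ by finitely many sheaves $V\otimes\mathcal O_{\mathfrak s}$. It remains to compute the contribution of one such sheaf along one orbit $Y$.

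Let $r$ be the codimension of $Y$, and let $N$ be its normal space at $e$. The degrees of $N$ are negative. The local cohomology sheaf sits in cohomological degree $r$. It has an exhaustive filtration whose quotients are the bundles on $Y$ with fibres $V\otimes\det N\otimes\operatorname{Sym}^kN$, for $k\ge0$. Moreover
$$(-1)^r\det N\cdot\sum_k\operatorname{Sym}^kN=1/D_Y.$$

For a bundle $\mathcal E$ on $Y$ with fibre $E$,
$$H^i(Y,\mathcal E)^K=H^i(K^e,E)=H^i(\mathfrak k^e_{>0},E)^{M_Y}.$$
The Euler characteristic is $[E\,U_Y]^{M_Y}$. Each power of $v$ receives only finitely many contributions, so we may add them. ∎

**Lemma 6.** The map $\operatorname{ev}_Y$ commutes with $F\mapsto\overline F$ and with $F\mapsto F^*$. The leading coefficient of $D_Y$ is $(-1)^a$, and $\eta_Y$ is even.

*Proof.* Let $m\in M_Y$ be semisimple. Since $L_Y$ is connected, we may assume that $m\in T$ and $h\in\mathfrak t$. Every nonzero $T$-weight of $\mathfrak g^m$ is a root of $\mathfrak k^m$. So for compatible positive systems, a real element of $\mathfrak t$ that is dominant for $\mathfrak k^m$ is also dominant for $\mathfrak g^m$.

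The triple lies in $\mathfrak g^m$, so $h$ and $-h$ are conjugate under $(G^m)^0$. Their $\mathfrak k^m$-dominant conjugates must therefore coincide. Hence $h$ and $-h$ are conjugate under $K^m$.

It follows that $F(mz^h,v)=F(mz^{-h},v)$ for all $F$ and $z$. This gives both commutation statements.

It also follows that $\mathfrak s_j\cong\mathfrak s_{-j}\cong\mathfrak s_j^*$ as $M_Y$-modules, and likewise for $\mathfrak k_j$. So $\mathfrak s_j^e=\mathfrak s_j-\mathfrak k_{j+2}$ is self-dual for $j\ge0$. If $u$ denotes the leading coefficient of $D_Y$, we get
$$\overline{D_Y}=u\,v^{-\eta_Y}D_Y.$$

Now take $F=I_Y(1)$. Since $\mathcal K$ has an $\iota$-fixed basis, $\iota F-F=(v-v^{-1})F'$ with $F'\in\mathcal K$. The evaluations of $F'$ vanish outside $\overline Y$, so $D_Y$ divides $\operatorname{ev}_YF'$ by Lemma 1. Therefore $v-v^{-1}$ divides $(-1)^au\,v^{-\eta_Y}-1$. Setting $v=1$ gives $u=(-1)^a$. Setting $v=-1$ then shows that $\eta_Y$ is even. ∎

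**Proof of part 1.** Give $\mathcal P=\bigoplus_Y\mathsf R(M_Y)$ the positive definite form in which the geometric parameters are orthonormal. Define
$$s:\mathcal K\to\mathcal P[v^{\pm1}],\qquad s(F)=\big(v^{-\eta_Y/2}\operatorname{ev}_YF\big)_Y.$$
Apply Lemma 5 to $FF'^*\in\mathcal K$, and use Lemma 6. This gives
$$(-1)^a(F,F')=\sum_Y\big[s(F)_Y\,s(F')_Y^*\,(1+O(v^{-1}))\big]^{M_Y}. \tag{8}$$

If $s(F)$ has top term $\ell v^d$, then (8) shows that $(-1)^a(F,F)$ has top term $\|\ell\|^2v^{2d}$. By Lemma 4(1), therefore,
$$s(\hat E_\mu)=\ell_\mu+O(v^{-1}),\qquad\|\ell_\mu\|=1.$$
A unit vector in the lattice $\mathcal P$ is, up to sign, a single geometric parameter. This proves part 1.

**Proof of part 2.** By (8) and Lemma 4(1), the $\ell_\mu$ are mutually orthogonal. So the map is injective.

We also have $s(J_\mu)=\ell_\mu+O(v^{-1})$. Since $J_\mu$ is $\iota$-fixed, Lemma 6 shows that the exponents of each $\operatorname{ev}_{Y'}J_\mu$ are symmetric about $0$. For $Y'\ne Y_\mu$ they thus lie in the open interval $(-\eta_{Y'}/2,\eta_{Y'}/2)$.

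By Lemma 1(3), $Y=Y_\mu$ is the only maximal orbit where the evaluation is nonzero, and $D_Y$ divides $\operatorname{ev}_YJ_\mu$. The exponents of $\operatorname{ev}_YJ_\mu$ lie in $[-\eta_Y/2,\eta_Y/2]$. Hence
$$\operatorname{ev}_YJ_\mu=\pm v^{-\eta_Y/2}\tau_\mu D_Y.$$
The uniqueness in Theorem B now gives
$$C(Y_\mu,\tau_\mu)=\pm v^{\eta_Y/2}J_\mu. \tag{9}$$
The $J_\mu$ span $\mathcal K$, and the $C(Y,\tau)$ are independent. So every geometric parameter occurs.

**Proof of part 3.** The first assertion follows from (9) and Lemma 4(2) on forgetting the grading.

Let $x$ be any extension of $(Y_\mu,\tau_\mu)$. In the basis $c(Y_\nu,\tau_\nu)$, its coefficient at $\mu$ is $1$. Choose a maximal $\nu\ge\mu$ whose coefficient is nonzero. By the first assertion, $[\nu]$ occurs in $x$. ∎

**Complex groups.** Here $\Sigma$ consists of all the roots, and the sign in (7) is $+$. So $\iota$ exchanges $v^{-a-|\Sigma|/2}E_\mu$ and $v^{-a-|\Sigma|/2}E_{w_0\mu}$. For a simple simply connected group this is Ostrik's involution, and the $J_\mu$ are his canonical basis up to signs and a common grading shift [O, §§2, 4]. By (9) and [B2, Cor. 1], the $c(Y,\tau)$ are then, up to sign, the classes of the simple perverse coherent sheaves. Thus Theorem B extends Bezrukavnikov's basis to all real groups.

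**Example.** Take $GL(3,\mathbb H)$ and $\mu=(2,0,0)$. Then $a=3$ and $n_\mu=1$. With $q=v^2$,
$$E_\mu=(1-q)^3(1+q)\big(\chi_{(2,0,0)}-q\chi_{(1,1,0)}+q^2+q^3\big).$$

| Orbit | $\eta_Y$ | Bound in Theorem D | $\deg_v\operatorname{ev}_YE_\mu$ |
|---|---|---|---|
| principal | 12 | 10 | 8 |
| middle | 20 | 14 | 14 |
| zero | 30 | 19 | 14 |

The leading coefficient at the middle orbit is $-1$. So $\mu$ corresponds to the trivial bundle on that orbit, in agreement with [Co].
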